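\documentclass{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\St}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\ini}{{\rm in}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Global weak solutions for an ideal gas]{Global Weak Solutions of the Navier--Stokes--Fourier System for an Ideal Gas in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

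\begin{abstract}
We consider the full compressible Navier--Stokes equations for an ideal polytropic gas on $\T^3$, with constant viscosities and constant heat conductivity. For all smooth initial data with positive density and positive, non-constant temperature, of any size, we construct global weak solutions. They conserve mass, momentum and total energy locally, and they satisfy the local entropy inequality with the full viscous and thermal production. No cold pressure or radiation term is added to the equations. Each datum has uncountably many such solutions, so weak--strong uniqueness fails in this class. The proof is by convex integration. Following an idea of Modena and Schenke for the stochastic transport equation, the amplitude of the defect is carried by the density alone. The main new point is that small cold packets of gas can carry an arbitrary entropy flux, which leaves room in the energy and entropy balances at the same time.
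\end{abstract}

\maketitle

\section{Introduction}

The density $\rho$, velocity $u$ and temperature $\theta$ of a viscous, heat conducting ideal gas on $\T^3=\R^3/\mathbb Z^3$ obey the Navier--Stokes--Fourier system
\begin{equation}\label{NSF}
\begin{cases}
\partial_t\rho+\dv(\rho u)=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u+\rho\theta I-\St)=0,\\
\partial_tE+\dv F=0,
\end{cases}
\end{equation}
where
\begin{gather*}
\St=\St(\nabla u)=\nu\big(\nabla u+\nabla u^T-\tfrac23\dv u\,I\big)+\nu'\dv u\,I,\\
E=\tfrac12\rho|u|^2+c_v\rho\theta,\qquad F=(E+\rho\theta)u-\St u-\kappa\nabla\theta .
\end{gather*}
The coefficients $\nu,c_v>0$ and $\nu',\kappa\ge0$ are constants. With the specific entropy $s=c_v\log\theta-\log\rho$, the second law of thermodynamics reads
\begin{equation}\label{ent}
\partial_t(\rho s)+\dv H\ge\sigma,\qquad H=\rho su-\kappa\nabla\log\theta,\qquad
\sigma=\frac{\St:\nabla u}{\theta}+\kappa|\nabla\log\theta|^2 .
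\end{equation}
Smooth solutions satisfy \eqref{ent} with equality. This paper is about the existence of global weak solutions of \eqref{NSF}--\eqref{ent} for large data.

\subsection{Literature overview: existence of solutions}

For the ideal gas, global solutions with large data are known in one dimension \cite{KS77} and under symmetry assumptions, see e.g.\ \cite{J96}. In three dimensions without symmetry they are known under smallness conditions \cite{MN80,H97,HL18}.

For barotropic flows with pressure $\rho^\gamma$, large weak solutions were constructed by Lions \cite{L98} for $\gamma\ge9/5$ and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP01} for $\gamma>3/2$. See \cite{HPZ26} for a recent extension to $\gamma>4/3$.

The large data theories for heat conducting fluids in three dimensions require other constitutive laws. Feireisl \cite{F04} includes an elastic pressure and a conductivity growing with $\theta$, and obtains the thermal energy balance as an inequality. Feireisl and Novotn\'y \cite{FN09} use a pressure growing like $\rho^{5/3}$, a radiation term and temperature dependent transport coefficients. They replace the last equation in \eqref{NSF} by its space integral. Bresch and Desjardins \cite{BD07} use density dependent viscosities and a singular cold pressure.

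For the ideal gas itself, the energy and entropy bounds control $\rho$ only in $L\log L$. They give no compactness for $\rho u\otimes u$, and they do not even show that $\rho|u|^2u$ or $\rho su$ is integrable. The existence problem is discussed in \cite[Chapter 8]{L98} and in \cite{F04,BD07}. To the best of our knowledge it has remained open, also for smooth data.

Weak--strong uniqueness holds in the setting of \cite{FN09}, see \cite{FN12}. For the ideal gas it is known under additional pointwise bounds on the weak solution \cite{BFN20}.

\subsection{Convex integration for fluids with variable density}

Convex integration was first applied to compressible fluids by De Lellis and Sz\'ekelyhidi \cite{DLS10}. Chiodaroli, Feireisl and Kreml \cite{CFK15} treated a heat conducting gas without viscosity. For viscous barotropic flows, Li, Qu, Zeng and Zhang \cite{LQZZ22} proved nonuniqueness with fractional dissipation. Huang and Zhou \cite{HZ26} recently reached the classical viscosity, for distributional solutions on which no energy inequality is imposed.

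Our method comes from the linear transport equation. Modena and Sz\'ekelyhidi \cite{MS18} introduced concentrated building blocks there, Modena and Sattig \cite{MS20} made them travelling blobs, and Bru\`e, Colombo and De Lellis \cite{BCDL21} obtained positive densities. In these works the defect is shared between density and velocity. Modena and Schenke \cite{MSch23} put all of it into the density, where it enters linearly. This allowed them to use one deterministic drift for all paths of a noise.

The construction closest to ours is that of X.~Li \cite{Li26} for the inhomogeneous incompressible Navier--Stokes equations. There, density profiles with nonnegative coefficients move with constant velocities and cancel a mass defect and a stress simultaneously. No energy inequality is imposed in \cite{Li26}, and the pressure is a free unknown.

\subsection{Main results and methods}

We write $z=\log\theta$ and
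\[
\cN=\rho(1+|u|)^3+\rho\,(|z|+|\log\rho|)(1+|u|).
\]

\begin{definition}\label{def:weak}
A triple $(\rho,u,\theta)$ with $\rho,\theta>0$ a.e.\ is a \textbf{global weak solution} with data $(\rho_\ini,u_\ini,\theta_\ini)$ if the following hold.
\begin{enumerate}
\item For every $T<\infty$ we have $u,\theta,z\in L^2(0,T;H^1)$, and $\cN$, $\rho\theta(1+|u|)$ and $\sigma$ are integrable on $(0,T)\times\T^3$.
\item Each equation $\partial_ta+\dv f=0$ in \eqref{NSF} holds in the form
\[
\iint(a\,\partial_t\psi+f\cdot\nabla\psi)+\int a_\ini\,\psi(0)=0\qquad\text{for all }\psi\in C_c^\infty([0,\infty)\times\T^3).
\]
\item For all such $\psi\ge0$,
\[
\iint(\rho s\,\partial_t\psi+H\cdot\nabla\psi+\sigma\psi)+\int\rho_\ini s_\ini\,\psi(0)\le0 .
\]
\end{enumerate}
\end{definition}

\begin{theorem}[Global existence and nonuniqueness]\label{thm}
Let $\rho_\ini,u_\ini,\theta_\ini$ be smooth on $\T^3$, with $\rho_\ini,\theta_\ini>0$ and $\theta_\ini$ not constant. Then there are uncountably many global weak solutions with these data, any two of which differ on every interval $(0,t)$. They satisfy
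\[
\rho\in C([0,\infty);L^1),\qquad u,\ \log\theta\in C([0,\infty);H^1),\qquad \cN\in L^\infty_{\rm loc}([0,\infty);L^1).
\]
The temperature is bounded above, and the density is bounded away from zero on bounded time intervals.
\end{theorem}

\begin{remark}
(a) Suppose that $\theta_\ini$ is constant. If the local classical solution has a non-constant temperature at some time, we can apply the theorem from that time on. So the only smooth positive data for which we obtain no global solution are those, if any exist, whose classical solution stays spatially isothermal and breaks down in finite time.

(b) We do not treat rough data. We also do not claim that the continuity equation holds in the renormalized sense, as it does in \cite{F04,FN09}, or that $\theta$ has a positive lower bound. Existence under these additional requirements is not decided here.

(c) The theorem shows that the conservation laws and \eqref{ent} do not select the classical solution.
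\end{remark}

The proof has three ingredients.

The first is the idea of \cite{MSch23}. A small packet of gas with mass $\mu$, velocity $V$, specific entropy $-K$ and negligible temperature contributes to every density and flux in \eqref{NSF}--\eqref{ent} a term which is \emph{linear} in $\mu$. We therefore put the amplitudes of all defects into the masses of such packets. The perturbations of $u$ and $\log\theta$ only steer and cool the packets. They are small in $H^1$ because points have zero capacity.

The second ingredient concerns admissibility. The packets need kinetic energy, and compressing them lowers the entropy. A classical solution has room for neither. However, very light and very cold packets can carry any entropy flux, and very fast ones can carry any energy flux. Only the space integrals of these two balances then constrain an approximate solution. If the temperature is not constant, we can move heat from warm to cold regions reversibly and gain room in both.

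The third ingredient is quantitative. Concentrating a mass $\mu$ at scale $r$ costs an entropy of order $\mu\log(1/r)$. The mass which still has to be concentrated must therefore be small compared with the inverse logarithm of the frequency. We keep it polynomially small. For the first approximate solution, this follows from a commutator estimate for a Galerkin system which is uniform in time.

\textit{Organisation of the paper:} Section \ref{sec:prelim} collects two elementary tools. Section \ref{sec:main} states the iteration proposition and a proposition on the initial stage, and deduces Theorem \ref{thm}. Sections \ref{sec:blocks}, \ref{sec:pert} and \ref{sec:defect} define the packets, the perturbations and the new defect. The iteration proposition is proved in Section \ref{sec:proof}, and the initial stage is constructed in Section \ref{sec:init}.

\section{Preliminaries}\label{sec:prelim}

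Unless stated otherwise, norms and integrals are taken over $\T^3$ at a fixed time. The norm $\|\cdot\|_{C^k}$ includes all space and time derivatives up to order $k$ at that time. Inequalities between symmetric matrices are meant as quadratic forms.

\subsection{Antidivergences}
For scalar $f$ let $\dv^{-1}f=\nabla\Delta^{-1}(f-\int f)$. For a vector field $f$ of mean zero let $\mathcal Rf=\nabla v+\nabla v^T-(\dv v)I$ with $v=\Delta^{-1}f$. Then $\mathcal Rf$ is symmetric and $\dv\mathcal Rf=f$.

\begin{lemma}\label{lem:anti}
Both operators are bounded on $L^1$ and on $C^0$. If $f$ has mean zero and is supported in a ball of radius $\ell\le1/4$, then $\|\dv^{-1}f\|_{L^1}\le C\ell\log(1/\ell)\|f\|_{L^1}$.
\end{lemma}
\begin{proof}
The convolution kernels are bounded by $C|x|^{-2}$ and their gradients by $C|x|^{-3}$. Hence they are integrable, and a translation by at most $\ell$ changes them by at most $C\ell\log(1/\ell)$ in $L^1$.
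\end{proof}

\subsection{Positive stresses without divergence}
Fix $0\le\psi_0\in C_c^\infty(\R^2)$ with $\psi_0=1$ on the disc of radius $4$. Let $\hat x_i$ denote $x$ with its $i$-th coordinate omitted. For small $\lambda$ define on $\T^3$
\[
\Gamma_\lambda(x)=\lambda^{-1}\sum_{i=1}^3\psi_0(\hat x_i/\lambda)\,e_i\otimes e_i .
\]
These are stresses of Mikado type \cite{DS17}. Positive divergence-free majorants of error terms are also used in \cite{HZ26}. The next lemma is immediate from the formula.

\begin{lemma}\label{lem:tubes}
We have $\dv\Gamma_\lambda=0$ and $\Gamma_\lambda\ge0$, and $\Gamma_\lambda\ge\lambda^{-1}I$ on $\{|x|\le4\lambda\}$. Moreover
\[
\|\Gamma_\lambda\|_{L^{3/2}}+\|\lambda\partial_\lambda\Gamma_\lambda\|_{L^{3/2}}\le C\lambda^{1/3}.
\]
\end{lemma}

\section{The main Proposition and the proof of the main Theorem}\label{sec:main}

\subsection{The defect system}
We consider
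\begin{equation}\label{DS}
\begin{cases}
\partial_t(\rho+n)+\dv(\rho u+j)=0,\\
\partial_t(\rho u+j)+\dv(\rho u\otimes u+\rho\theta I-\St+R)=0,\\
\partial_t(E+\frac12\tr R)+\dv(F+Q)=0,\\
\partial_t(\rho s-B)+\dv(H-G)=\sigma+\zeta .
\end{cases}
\end{equation}
Here $n,B$ are scalars, $j,Q,G$ are vectors, $R$ is a symmetric matrix, and $\zeta$ depends only on $t$. We call $D=(n,j,R,Q,B,G)$ the defect. We think of it as gas which has not yet been placed. A unit mass with velocity $V$ and specific entropy $-K$ corresponds to the defect
\[
\mathsf D(V,K)=\big(1,\ V,\ V\otimes V,\ \tfrac12|V|^2V,\ K,\ KV\big).
\]
We write
\[
\cM=\begin{pmatrix}n&j^T\\ j&R\end{pmatrix},\qquad
\cU=\big(\rho+n,\ \rho u+j,\ E+\tfrac12\tr R,\ \rho s-B\big),\qquad
\sigma^{\rm v}=\frac{\St:\nabla u}{\theta}.
\]
The next definition involves constants $A\ge2$ and $\e_*>0$, which are fixed by Proposition \ref{prop:step}.

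\begin{definition}\label{def:state}
A \textbf{scale} is a $1$-Lipschitz function $\e:(0,\infty)\to(0,\e_*]$ with $\e(t)\le t$. An \textbf{$\e$-state} is a smooth solution of \eqref{DS} on $(0,\infty)\times\T^3$ such that, at every time,
\begin{gather}
\|(\rho,u,z)\|_{C^3}+\|\sigma^{\rm v}\|_{C^1}+\|D\|_{C^1}\le\e^{-1},\qquad \theta\le\e^{-1},\label{st1}\\
\rho\ge\e,\qquad\zeta\ge\e,\qquad\cM\ge\e I,\qquad B\ge A\log(1/\e)\,n.\label{st2}
\end{gather}
The size of its defect is the function of time
\[
[D]_\e=\int\Big(|D|+\log(1/\e)\,|\cM|+|\cM|^{3/2}n^{-1/2}\Big)dx .
\]
\end{definition}

\begin{proposition}[Iteration]\label{prop:step}
There are constants $A,b,C_*\ge2$ and $\e_*\in(0,\frac14)$, depending only on $\nu,\nu',\kappa,c_v$, with the following property. For every scale $\e$ the function $\e^b$ is a scale, and for every $\e$-state there is an $\e^b$-state, marked by the index $1$, such that at every time
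\begin{gather}
\rho_1\ge\rho,\qquad\theta_1\le\max\{\theta,1\},\qquad\|u_1-u\|_{H^1}+\|z_1-z\|_{H^1}\le\e,\label{it1}\\
\|\cN_1-\cN\|_{L^1}\le C_*[D]_\e+\e,\label{it2}\\
[D_1]_{\e^b}\le\e,\label{it3}\\
\Big|\int(\cU_1-\cU)\psi\Big|\le\e\|\psi\|_{C^1}\quad\text{for all }\psi\in C^1(\T^3).\label{it4}
\end{gather}
\end{proposition}

Let $\dot\the_\ini$ denote the initial value of $\partial_t\theta$ for a classical solution, that is,
\begin{equation}\label{slope}
c_v\rho_\ini(\dot\theta_\ini+u_\ini\cdot\nabla\theta_\ini)=\kappa\Delta\theta_\ini+\St(\nabla u_\ini):\nabla u_\ini-\rho_\ini\theta_\ini\dv u_\ini .
\end{equation}

\begin{proposition}[Initial stage]\label{prop:init}
Let the data be smooth, with $\rho_\ini,\theta_\ini>0$ and $\int\rho_\ini u_\ini=0$. Let $\phi\in C^\infty(\T^3)$ satisfy
\begin{equation}\label{phi}
\int\rho_\ini\,\phi<0<\int\rho_\ini\,\phi/\theta_\ini .
\end{equation}
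Then there are a scale with $\e(t)\le t^2$ and an $\e$-state which is smooth up to $t=0$, such that:
\begin{enumerate}
\item $\theta$ is bounded, and $[D]_\e$ is bounded on bounded time intervals;
\item at $t=0$ the triple $(\rho,u,\theta)$ equals the data, $n,j,R,B$ vanish, and $\partial_t\theta=\dot\theta_\ini+\phi$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem \ref{thm}}

\begin{proof}[Proof of Theorem \ref{thm} assuming Propositions \ref{prop:step} and \ref{prop:init}]
\textit{Initial stage.} After a Galilean transformation, $\int\rho_\ini u_\ini=0$. Let $\bar\theta=\int\rho_\ini\theta_\ini/\int\rho_\ini$. Since $\theta_\ini$ is not constant, Jensen's inequality gives $\int\rho_\ini(\bar\theta/\theta_\ini-1)>0$. Thus $\phi=\bar\theta-\theta_\ini-c$ satisfies \eqref{phi} for small $c>0$. Take the state of Proposition \ref{prop:init}, mark it by the index $0$, and call its scale $\e_0$.

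\smallskip
\textit{Construction of the sequence.} Proposition \ref{prop:step} gives $\e_k$-states with $\e_k=\e_0^{b^k}$, and $\sum_k\e_k\le2\e_0$. By \eqref{it1}, $u_k$ and $z_k$ converge in $H^1$, uniformly in time. The limits satisfy
\begin{equation}\label{close}
\|u-u_0\|_{H^1}+\|z-z_0\|_{H^1}\le2t^2 .
\end{equation}
The $\theta_k$ are uniformly bounded. We set $\theta=e^z$.

By \eqref{it4}, each $\cU_k(t)$ tends in distributions to $(\rho_\ini,\rho_\ini u_\ini,E_\ini,\rho_\ini s_\ini)$ as $t\to0$. In particular $\int(\rho_k+n_k)=\int\rho_\ini$. The $\rho_k$ increase, so they have a limit $\rho\ge\rho_0$ with $\|\rho-\rho_k\|_{L^1}\le\int n_k$. By \eqref{it3} this convergence is uniform in time. Hence $\rho,u,z$ have the stated continuity for $t>0$. Continuity at $t=0$ follows from \eqref{close} and $n_0(0)=0$.

\smallskip
\textit{Passage to the limit.} By \eqref{it2} and \eqref{it3}, all $\cN_k$ are dominated by
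\[
\cN_0+\sum_k|\cN_{k+1}-\cN_k|\in L^\infty_{\rm loc}([0,\infty);L^1).
\]
Pass to a subsequence along which $u_k,z_k$ and their gradients converge a.e. All terms of \eqref{NSF}--\eqref{ent} which contain $\rho_k$ converge in $L^1_{\rm loc}([0,\infty)\times\T^3)$ by dominated convergence. So do $\St_k$, $\St_ku_k$, $\nabla z_k$ and $\nabla\theta_k=\theta_k\nabla z_k$, by the convergence in $H^1$. Also $D_k\to0$ in this space.

Now test \eqref{DS} with $\psi\in C_c^\infty([0,\infty)\times\T^3)$ and let $k\to\infty$. The first three equations give item (2) of Definition \ref{def:weak}. In the fourth we take $\psi\ge0$, drop $\zeta_k>0$ and apply Fatou's lemma to $\sigma_k\ge0$. This gives item (3) and the integrability of $\sigma$.

\smallskip
\textit{Nonuniqueness.} By \eqref{close}, $z$ is differentiable in $H^1$ at $t=0$, with derivative $(\dot\theta_\ini+\phi)/\theta_\ini$. Every positive multiple of $\phi$ satisfies \eqref{phi}, and different multiples give different derivatives.
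\end{proof}

\section{Definition of the packets}\label{sec:blocks}

In Sections \ref{sec:blocks}--\ref{sec:proof} an $\e$-state is fixed.

\subsection{Choice of parameters}
Set
\[
\delta=\e^{q_1},\qquad\tau=\e^{q_2},\qquad\ell=\e^{q_3},\qquad r=\e^{q_4},\qquad A=2(3c_v+4)q_4 .
\]
For $x\in\{\e,\delta,\tau,\ell,r\}$ the symbol $P_x$ stands for $x^{-C}$. Here $C$ is a numerical constant which may change from line to line, but does not depend on $q_1,\dots,q_4,b$.

We choose $q_1,q_2,q_3,q_4,b$ in this order, each large in terms of the previous ones. We can then assume
\begin{equation}\label{hier}
\delta^{1/2}P_\e\le1,\qquad\tau P_\delta\le1,\qquad\ell^{1/3}P_\tau\le1,\qquad r^{1/3}P_\ell\le1,\qquad\e^bP_r\le1
\end{equation}
for the finitely many $P$'s which occur below.

The constant $\e_*$ is chosen last. It is so small that all the powers of $\e$ just introduced, including $\e^b$, are $\frac12$-Lipschitz. It is also so small that $C\log(1/\e)\le1/\e$ for every constant $C$ below, even if $C$ depends on $q_1,\dots,q_4,b$ or on the physical coefficients. Such factors are absorbed in the $P$'s.

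\subsection{Decomposition of the defect}
Let $K_0=\frac A2\log(1/\e)=(3c_v+4)\log(1/r)$ and $\Phi(V,K)=(1+|V|)^3+K(1+|V|)$.

\begin{lemma}\label{lem:atoms}
There are functions $a_k\ge0$, $V_k\in\R^3$, $K_k\ge K_0$ of $(t,x)$, for $1\le k\le19$, whose values and local Lipschitz constants are bounded by $P_\delta$, such that
\begin{gather}
\sum_ka_k\mathsf D(V_k,K_k)=\big((1-\delta)(n,j,R),\ Q,\ (1-\sqrt\delta)B,\ G\big)+O(\delta^2),\label{at1}\\
\int\sum_ka_k\Phi(V_k,K_k)\le C_*[D]_\e .\label{at2}
\end{gather}
\end{lemma}
\begin{proof}
The Schur complement $R-j\otimes j/n$ of $\cM$ is at least $\e I$. So $S=(R/n-j\otimes j/n^2)^{1/2}\ge\e I$ is Lipschitz with constant $P_\e$. The first six triples $(a,V,K)$ are
\[
\big(\tfrac16(1-\delta)n,\ \ j/n\pm\sqrt3\,Se_i,\ \ K_0\big),\qquad i=1,2,3.
\]
They produce exactly $(1-\delta)(n,j,R)$ in the first three components, and some $Q'$, $(1-\delta)K_0n$, $G'$ in the last three. Their velocities satisfy $1+|V|^2\le C|\cM|/n$. Hence $|Q'|$, $|G'|$ and their contribution to $\sum a\Phi$ are at most $C(|\cM|^{3/2}n^{-1/2}+K_0|\cM|)$.

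Let $U=\delta^{-3}$ and $x^\pm=\max\{\pm x,0\}$. The remaining triples are
\begin{gather*}
\big(2U^{-3}(Q-Q')_i^\pm,\ \pm Ue_i,\ K_0\big),\qquad
\big(U^{-5}(G-G')_i^\pm,\ \pm Ue_i,\ U^4\big),\qquad i=1,2,3,\\
\big(U^{-4}[(1-\sqrt\delta)B-(1-\delta)K_0n],\ 0,\ U^4\big).
\end{gather*}
The last mass is nonnegative because $B\ge2K_0n$. These three groups supply the missing parts of $Q$, $G$ and $(1-\sqrt\delta)B$, respectively. All their other contributions are at most $U^{-1}P_\e\le\delta^2$. They add at most $C(|Q-Q'|+|G-G'|+B)$ to $\sum a\Phi$.
\end{proof}

In the last thirteen triples, $V$ and $K$ are fixed in advance and the defect enters only through the masses. This is the ansatz of \cite{MSch23}.

\subsection{The packets}
The map $t\mapsto t+\tau(t)$ is an increasing bijection of $(0,\infty)$ without fixed points. Let $(t_i)_{i\in\mathbb Z}$ be the orbit of $1$. Choose a smooth partition of unity $(\phi_i)$ on $(0,\infty)$ with $\supp\phi_i\subset(t_{i-1},t_{i+1})$ and $|\phi_i^{(k)}|\le C_k\tau(t_i)^{-k}$.

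On $(t_{i-1},t_{i+1})$, each of $\e,\delta,\tau,\ell,r$ stays within a factor $2$ of its value at $t_i$. In all objects attached to the index $i$ we freeze these parameters at $t_i$. For each $i$, let $N_i=\lceil1/\tau\rceil$ and divide $\T^3$ into cubes $\mathsf C$ of side $1/\lceil\ell^{-2}\rceil$, with centres $y_{\mathsf C}$.

A \textbf{packet} is an index $\alpha=(i,k,\mathsf C,m)$ with $1\le k\le19$ and $m\in\{0,\dots,N_i-1\}$. We attach to it
\begin{gather*}
\mu=\frac{|\mathsf C|}{N_i}\,a_k(t_i,y_{\mathsf C}),\qquad V=V_k(t_i,y_{\mathsf C}),\qquad K=K_k(t_i,y_{\mathsf C}),\\
X(t)=y_\alpha+(t-t_i)V,\qquad\xi(t)=N_i\phi_i(t)-m,
\end{gather*}
where $y_\alpha\in\mathsf C$ is chosen below. We usually omit the index $\alpha$ on these quantities.

The packet is \emph{active} at time $t$ if $\xi(t)>0$. An active packet is \emph{loaded} if $\xi(t)\ge1$, and \emph{loading} otherwise. The index $m$ staggers the loading times, so that only a small fraction of the mass is loading at any moment. Asynchronous building blocks were used for a related purpose in \cite{BCK24}.

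Sums over $\alpha$ always run over the active packets. There are at most $P_\ell$ of them, $\mu\le1$, and $\sum\mu\le P_\delta$. We call a quantity attached to a packet \textbf{negligible} if it is bounded by $P_\tau\mu\ell^{1/3}+P_\ell r^{1/3}$. By \eqref{hier},
\begin{equation}\label{negl}
\text{the sum over all active packets of a negligible quantity is at most }\tau .
\end{equation}

\begin{lemma}\label{lem:disj}
The $y_\alpha$ can be chosen so that the balls $\mathsf B_\alpha=\{|x-X_\alpha(t)|\le4r\}$ of the active packets are pairwise disjoint at all times.
\end{lemma}
\begin{proof}
Enumerate the packets and choose the points one after another. At most $P_\ell$ other packets are ever active together with $\alpha$. Each one already placed forbids for $y_\alpha$ a $Cr$-neighbourhood of a segment of length at most $\tau P_\delta\le1$. The forbidden volume is at most $r^2P_\ell<|\mathsf C|$.
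\end{proof}

Fix a smooth radial $\eta\ge0$ with compact support in the open unit ball and $\int\eta=1$. Write $\eta_\lambda=\lambda^{-3}\eta(\cdot/\lambda)$, and set $\vt^0=\mu\,\eta_\ell(x-X(t))$.

\begin{lemma}\label{lem:sum}
Let $f$ be $\Phi$ or a component of $\mathsf D$. Then, pointwise,
\[
\Big|\sum_{\rm loaded}\vt^0f(V,K)-\sum_ka_kf(V_k,K_k)\Big|+\sum_{\rm loading}\vt^0\le\tau P_\delta .
\]
\end{lemma}
\begin{proof}
Fix $i,k,m$ and $t\in\supp\phi_i$. The map $\Psi(y)=y+(t-t_i)V_k(t_i,y)$ differs from the identity by at most $\tau P_\delta$ in the Lipschitz norm. It is therefore a bi-Lipschitz homeomorphism with Jacobian $1+O(\tau P_\delta)$. Since $|X(t)-\Psi(y)|\le C\ell^2$ for $y\in\mathsf C$, we get
\[
\sum_{\mathsf C}|\mathsf C|\,\eta_\ell(x-X(t))=\int\eta_\ell(x-\Psi(y))\,dy+O(\ell)=1+O(\tau P_\delta).
\]
In each nonzero term, $(t_i,y_{\mathsf C})$ lies within $\tau P_\delta$ of $(t,x)$. So we may evaluate $a_k,V_k,K_k$ at $(t,x)$, with an error $\tau P_\delta$. Finally, $\lfloor N_i\phi_i(t)\rfloor$ values of $m$ are loaded and at most one is loading. We conclude by summing over $m$, $k$ and the at most two relevant $i$.
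\end{proof}

\section{Defining the perturbations}\label{sec:pert}

A packet is loaded in six consecutive steps as $\xi$ goes from $0$ to $1$. For $p=1,\dots,6$ fix a smooth function with values in $[0,1]$, equal to $0$ for $\xi\le(p-1)/6$ and to $1$ for $\xi\ge p/6$. Let $\beta_p(t)$ be its composition with $\xi(t)$. Time derivatives of $\beta_p$ up to order four are bounded by $P_\tau$.

The first step acts only on the defect. In the second step the packet contracts. We set
\[
\lambda(t)=\ell\,(r/\ell)^{\beta_2},\qquad\vt=\mu\,\eta_\lambda(x-X),\qquad W=V+\frac{\dot\lambda}{\lambda}(x-X).
\]
Time derivatives of $\lambda$ up to order four are bounded by $P_\tau\lambda$. Let $\tilde\eta$ be the radial function supported in the unit ball with $\nabla\tilde\eta(y)=-y\eta(y)$, and let $\pi=\mu\lambda\ddot\lambda\,\tilde\eta_\lambda(x-X)$. The trajectories of $W$ are $X+\lambda y$, with acceleration $\ddot\lambda y$. Hence
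\begin{equation}\label{blob}
\partial_t\vt+\dv(\vt W)=0,\qquad\partial_t(\vt W)+\dv(\vt W\otimes W+\pi I)=0 .
\end{equation}
The pair $(\vt^0,V)$ solves the same equations with $\pi=0$.

The last four steps take place when $\lambda=r$. They reset the temperature near the packet to $1$, set the gas in motion, cool the core, and insert the mass. For $p=3,4,5$ let $\chi_p$ be a fixed smooth function of $(x-X)/r$ with values in $[0,1]$. We take it equal to $1$ for $|x-X|\le(6-p)r$ and supported in $\{|x-X|<(7-p)r\}$. On the ball $\mathsf B_\alpha$ of an active packet define
\begin{equation}\label{pert}
z_1=(1-\beta_3\chi_3)z-\beta_5\chi_5L,\qquad u_1=u+\beta_4\chi_4(V-u),\qquad\rho_1=\rho+\beta_6\vt,
\end{equation}
where the constant $L$ is given by
\begin{equation}\label{L}
c_vL=K-\int\eta_r\log(1+\mu\eta_r)\,dx .
\end{equation}
Outside these balls nothing is changed. The new fields are smooth.

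Since $\log(1+\mu\eta_r)\le4\log(1/r)$ and $K\ge K_0$, we have $3\log(1/r)\le L\le K/c_v$. Wherever $\beta_6\vt\neq0$ we have $u_1=V$ and $\theta_1=e^{-L}\le r^3$. The inserted mass therefore has a bounded pressure:
\begin{equation}\label{cold}
\beta_6\vt\,\theta_1\le C .
\end{equation}

For any expression $f$ in $(\rho,u,\theta)$, we denote its increment due to the packet $\alpha$ by $f^\alpha=(f_1-f)\mathbf 1_{\mathsf B_\alpha}$. By Lemma \ref{lem:disj}, $f_1=f+\sum f^\alpha$, also for nonlinear expressions. We write $D_t=\partial_t+V\cdot\nabla$.

\begin{lemma}\label{lem:pert}
The following bounds hold pointwise on $\mathsf B_\alpha$:
\begin{gather}
|u^\alpha|+|z^\alpha|+|(\rho\theta)^\alpha|+r|\nabla(u^\alpha,z^\alpha,\theta^\alpha)|+r^2|\sigma^\alpha|\le P_\delta,\label{p1}\\
\big|F^\alpha-\tfrac12\beta_6\vt|V|^2V\big|+\big|H^\alpha-(\rho s)^\alpha V\big|\le P_\delta/r,\label{p2}\\
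|(\rho s)^\alpha|+|\cN^\alpha|\le C\beta_6\vt\,\Phi(V,K)+P_\delta,\label{p3}\\
|D_t(\rho\theta)^\alpha|+r|D_t\St^\alpha|\le P_\tau,\qquad|D_t(\rho s)^\alpha|\le P_\tau(1+\vt).\label{p4}
\end{gather}
If $\alpha$ is loaded, then $|\int(\rho s)^\alpha+K\mu|\le r$. Finally,
\[
\|(\rho_1,u_1,z_1)\|_{C^3}+\|\sigma_1^{\rm v}\|_{C^1}\le P_r .
\]
\end{lemma}
\begin{proof}
The temperature has no polynomial lower bound, so $\sigma^{\rm v}$ needs some care. The velocity is changed only where $\beta_3\chi_3=1$. The gas is cooled by $L$ only where $\nabla u_1=0$. Therefore
\[
\sigma^{\rm v}_1=e^{\beta_3\chi_3z}\sigma^{\rm v}+\St_1:\nabla u_1-\St:\nabla u\quad\text{on }\mathsf B_\alpha .
\]
Both $e^{\beta_3\chi_3z}$ and $\theta_1$ are at most $\max\{\theta,1\}\le1/\e$. With \eqref{st1}, \eqref{pert} and \eqref{cold}, this gives \eqref{p1} and the last assertion.

Estimate \eqref{p2} follows from \eqref{p1}, because $u_1=V$ wherever $\rho_1\ne\rho$. On that set $|z_1|+|\log\rho_1|\le CK$, which gives \eqref{p3}. For \eqref{p4}, note that $D_t$ annihilates functions of $x-X$, so it falls only on the $\beta_p$ and on the old fields.

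Let $\alpha$ be loaded. Using $\vt\,|\log(\rho+\vt)-\log(1+\vt)|\le|\rho-1|$, we find
\[
(\rho s)^\alpha=-\vt\,\big(c_vL+\log(1+\vt)\big)+O(P_\delta)\quad\text{on }\mathsf B_\alpha .
\]
By \eqref{L}, the integral equals $-K\mu+O(P_\delta r^3)$.
\end{proof}

\section{Definition and estimates of the defect terms}\label{sec:defect}

We set $D_1=D+\sum D^\alpha$ and $\zeta_1=\zeta+\sum\zeta^\alpha$. The increments are defined so that the contribution of each packet to each equation in \eqref{DS} vanishes. They are smooth and vanish when $\xi\le0$. Hence the new fields are a smooth solution of \eqref{DS}. Terms written $O(\delta^2)$ in this section are bounded pointwise.

\subsection{Mass and momentum}
Let
\[
Y=\pi I+\St^\alpha-(\rho\theta)^\alpha I-\rho\,(u\otimes u)^\alpha .
\]
By \eqref{p1}, there is a constant $\Lambda=P_\tau$ such that
\[
|Y|\le\Lambda\mu\lambda^{-1}\mathbf 1_{\{|x-X|\le\lambda\}}+(\Lambda-1)r^{-1}\mathbf 1_{\mathsf B_\alpha}.
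\]
Moreover, $Y$ and $u^\alpha$ vanish unless $\beta_1=1$. Put $\Gamma=\beta_1\Lambda\,(\mu\Gamma_\lambda+\Gamma_r)(x-X)$. By Lemma \ref{lem:tubes}, $\|Y+\Gamma\|_{L^{3/2}}$ is negligible, and
\begin{equation}\label{Ypos}
Y+\Gamma\ge0,\qquad\qquad Y+\Gamma\ge r^{-1}I\quad\text{where }u^\alpha\ne0 .
\end{equation}
Define
\begin{align*}
n^\alpha&=(1-\beta_6)\vt-\vt^0,\\
j^\alpha&=(1-\beta_6)\vt W-\vt^0V-\rho u^\alpha,\\
R^\alpha&=(1-\beta_6)\vt W\otimes W-\vt^0V\otimes V+Y+\Gamma-c_\alpha(t)I .
\end{align*}
The negligible function $c_\alpha$ is chosen in the next subsection. We obtain
\begin{gather*}
\rho^\alpha+n^\alpha=\vt-\vt^0,\qquad(\rho u)^\alpha+j^\alpha=\vt W-\vt^0V,\\
(\rho u\otimes u+\rho\theta I-\St)^\alpha+R^\alpha=\vt W\otimes W+\pi I-\vt^0V\otimes V+\Gamma-c_\alpha I .
\end{gather*}
By \eqref{blob} and $\dv\Gamma=0$, the first two equations in \eqref{DS} are preserved.

\begin{lemma}\label{lem:M}
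Let $n_L=\sum(1-\beta_6)\vt$. Then $n_1=\delta n+n_L+O(\delta^2)$, and
\[
\cM_1\ge\tfrac12\delta\e I,\qquad\int\big(|\cM_1|+|\cM_1|^{3/2}n_1^{-1/2}\big)\le\delta P_\e .
\]
\end{lemma}
\begin{proof}
By \eqref{at1}, \eqref{negl} and Lemma \ref{lem:sum},
\[
\cM_1=\delta\cM+O(\delta^2)+\sum(1-\beta_6)\vt\,(1,W)\otimes(1,W)+\mathcal Y,\qquad
\mathcal Y=\sum\begin{pmatrix}0&-\rho(u^\alpha)^T\\-\rho u^\alpha&Y+\Gamma\end{pmatrix}.
\]
This contains the formula for $n_1$. At each point at most one $u^\alpha$ is nonzero. So \eqref{Ypos} and Young's inequality give $\mathcal Y\ge-rP_\delta I\ge-\delta^2I$. Since $\cM\ge\e I$, the lower bound follows.

Only loading packets contribute to $n_L$, so $\int n_L\le\tau P_\delta$ by Lemma \ref{lem:sum}. We also have
\[
\|\mathcal Y\|_{L^{3/2}}\le\tau,\qquad|\cM_1|\le C\delta/\e+P_\delta n_L+|\mathcal Y|,\qquad n_1\ge\tfrac12\delta\e+n_L .
\]
The integral is therefore at most $C(\delta/\e)^{3/2}(\delta\e)^{-1/2}+\tau P_\delta\le\delta P_\e$.
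\end{proof}

\subsection{Energy}
Set
\[
e=\tfrac12\vt\,(|W|^2-|V|^2)+(c_v-\tfrac32)(\rho\theta)^\alpha+\tfrac12\tr(\St^\alpha+\pi I+\Gamma),\qquad c_\alpha=\tfrac23\int e .
\]
By Lemmas \ref{lem:tubes} and \ref{lem:pert}, $\|e\|_{L^1}$ and $\|D_te\|_{L^1}$ are negligible. Taking the trace of the increment of the momentum flux, we find
\begin{equation}\label{Einc}
E^\alpha+\tfrac12\tr R^\alpha=\tfrac12|V|^2(\vt-\vt^0)+e-\textstyle\int e .
\end{equation}
The third equation in \eqref{DS} is therefore preserved if we define
\[
Q^\alpha=\tfrac12|V|^2(\vt W-\vt^0V)+eV-\dv^{-1}(D_te)-F^\alpha .
\]

\begin{lemma}\label{lem:Q}
We have $\|Q_1\|_{L^1}\le C\delta^2$.
\end{lemma}
\begin{proof}
By \eqref{p2} and Lemma \ref{lem:anti}, $Q^\alpha$ differs from $\frac12|V|^2((1-\beta_6)\vt W-\vt^0V)$ by a term with negligible $L^1$ norm. By \eqref{at1} and Lemma \ref{lem:sum}, $\sum\frac12|V|^2\vt^0V=Q+O(\delta^2)$. The remaining terms are bounded by $P_\delta n_L$.
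\end{proof}

\subsection{Entropy}
The part of a loading packet which is still in the defect will have to be concentrated at a finer scale in the next stage. We reserve entropy for it through the term
\[
\hat\vt=\e^{-1}\beta_1(1-\beta_6)\vt .
\]
Define
\[
\gamma(t)=\int\big((\rho s)^\alpha-\hat\vt\big),\qquad B^\alpha=\hat\vt+\gamma\,\eta_\ell(x-X),\qquad g=(\rho s)^\alpha-B^\alpha .
\]
Then $g$ has mean zero and is supported in $\{|x-X|\le\ell\}$. By \eqref{p3} and \eqref{p4},
\begin{equation}\label{gest}
\|g\|_{L^1}+\|D_tg\|_{L^1}\le P_\tau(\mu+r).
\end{equation}
Finally set
\[
\zeta^\alpha=-\int\sigma^\alpha,\qquad G^\alpha=H^\alpha-gV+\dv^{-1}(D_tg-\sigma^\alpha).
\]
Then $\partial_tg+\dv(H^\alpha-G^\alpha)=\sigma^\alpha+\zeta^\alpha$, so the last equation in \eqref{DS} is preserved.

\begin{lemma}\label{lem:B}
We have $\zeta_1\ge\e/2$, $\ B_1\ge n_1/(2\e)$ and $\|B_1\|_{L^1}+\|G_1\|_{L^1}\le\sqrt\delta\,P_\e$.
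\end{lemma}
\begin{proof}
By \eqref{p1}, $\|\sigma^\alpha\|_{L^1}\le rP_\delta$ is negligible. Hence $\zeta_1\ge\e-\tau$.

By Lemma \ref{lem:pert}, $|\gamma+K\mu|\le r$ for loaded packets, and $|\gamma|\le P_\delta\mu+r$ for loading ones. Also $\sum r\,\eta_\ell(x-X)\le rP_\ell\le\delta^2$. So \eqref{at1} and Lemma \ref{lem:sum} give
\begin{equation}\label{Bsum}
B_1=\sqrt\delta\,B+\sum\hat\vt+O(\delta^2),\qquad G+\sum B^\alpha V=\sum\hat\vt\,V+O(\delta^2).
\end{equation}
Since $(1-\beta_1)\vt\le\vt^0$, Lemma \ref{lem:sum} yields $2\e\sum\hat\vt\ge n_L-\delta^2$. We also know that $B\ge n\ge\e$ and $\sqrt\delta\le\e$. Therefore
\[
2\e B_1\ge2\delta n+n_L-C\delta^2\ge n_1 .
\]

It remains to bound the $L^1$ norms. We have
\[
G^\alpha-B^\alpha V=\big(H^\alpha-(\rho s)^\alpha V\big)+\dv^{-1}(D_tg)-\dv^{-1}\sigma^\alpha .
\]
The first and third terms have negligible $L^1$ norm, by \eqref{p2} and \eqref{p1}. The function $D_tg$ has mean zero and is supported in a ball of radius $\ell$. So the second term also has negligible $L^1$ norm, by \eqref{gest} and Lemma \ref{lem:anti}. Since $\int\sum\hat\vt\le\tau P_\delta$, the claim follows from \eqref{Bsum}.
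\end{proof}

\section{Proof of Proposition \ref{prop:step}}\label{sec:proof}

We first check that the new solution is an $\e^b$-state.

The old defect enters $D^\alpha$ only through the constants $\mu,V,K$. The old fields enter through $\sigma^{\rm v}$ and through derivatives of $\rho,u,z$ of order at most two. The operator $\dv^{-1}$ commutes with derivatives and is bounded on $C^0$. Hence $\|D_1\|_{C^1}\le P_r$. Together with Lemma \ref{lem:pert} and \eqref{hier}, this gives \eqref{st1} for $\e^b$.

The conditions \eqref{st2} follow from $\rho_1\ge\rho$ and from Lemmas \ref{lem:M} and \ref{lem:B}, because $A\log(\e^{-b})\le1/(2\e)$.

We turn to the estimates. The pointwise bounds in \eqref{it1} are clear from \eqref{pert}. By \eqref{p1}, $\|u^\alpha\|_{H^1}+\|z^\alpha\|_{H^1}\le P_\delta r^{1/2}$ is negligible, which gives the rest of \eqref{it1}.

By \eqref{p3}, Lemma \ref{lem:sum} and \eqref{at2},
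\[
\|\cN_1-\cN\|_{L^1}\le C\int\sum\vt^0\,\Phi(V,K)+\tau\le C\,C_*[D]_\e+\tau P_\delta .
\]
This is \eqref{it2} after enlarging $C_*$. Lemmas \ref{lem:M}, \ref{lem:Q} and \ref{lem:B} give $[D_1]_{\e^b}\le\sqrt\delta P_\e\le\e$, which is \eqref{it3}.

Finally, the increments of the four components of $\cU$ are $\vt-\vt^0$, $\ \vt W-\vt^0V$, the right-hand side of \eqref{Einc}, and $g$. The functions $\vt-\vt^0$ and $g$ have mean zero and are supported in a ball of radius $\ell$. The functions $\vt(W-V)$ and $e$ have negligible $L^1$ norm. So the integral of each increment against $\psi$ is negligible if $\|\psi\|_{C^1}\le1$, and \eqref{it4} follows from \eqref{negl}. \qed

\section{Proof of Proposition \ref{prop:init}}\label{sec:init}

We construct an approximate flow with strict inequalities in the integrated energy and entropy balances. We then mollify it and split it into a gas and a defect. The use of mollification and Jensen's inequality to obtain a positive stress is familiar from the compressible Euler equations, see \cite{CVY21}.

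The notation of Sections \ref{sec:blocks}--\ref{sec:proof} is no longer in force. Constants may now depend on the data and on $\phi$. We write $\bar t=t/(1+t)$ and $M=\int\rho_\ini$. Quantities such as $\hat E,\hat s,\hat\sigma$ are computed from $(\hat\rho,\hat u,\hat\theta)$, and $\hat m=\hat\rho\hat u$.

\subsection{Gaining energy and entropy near $t=0$}
For small $t$ put
\[
\hat\theta=\theta_\ini+t(\dot\theta_\ini+\phi),\qquad\hat m=\rho_\ini u_\ini+t\,m'+t^2m'',\qquad\hat\rho=\rho_\ini-\int_0^t\dv\hat m .
\]
Consider the residual $f=\partial_t\hat m+\dv(\hat\rho\hat u\otimes\hat u+\hat\rho\hat\theta I-\hat\St)$. Choose $m'(x)$ so that $f(0)=0$, and then $m''(x)$ so that $\partial_tf(0)=0$. Both are divergences, so $f$ has mean zero. For large $C$ the tensor $\hat R=Ct^2I-\mathcal Rf$ satisfies $\hat R\ge t^2I$, and
\begin{equation}\label{hat}
\partial_t\hat\rho+\dv\hat m=0,\qquad\partial_t\hat m+\dv(\hat\rho\hat u\otimes\hat u+\hat R+\hat\rho\hat\theta I-\hat\St)=0 .
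\end{equation}
At $t=0$ the first time derivatives are those of a classical solution, except for the term $\phi$. Hence, at $t=0$,
\[
\frac d{dt}\int\hat E=c_v\int\rho_\ini\phi<0,\qquad\frac d{dt}\int\hat\rho\hat s-\int\hat\sigma=c_v\int\frac{\rho_\ini\phi}{\theta_\ini}>0 .
\]
So there are $t_0,\varsigma>0$ such that the fields are smooth on $[0,t_0]$, with $\hat\rho,\hat\theta>0$ and
\begin{equation}\label{slack}
\int\big(\hat E+\tfrac12\tr\hat R\big)\le\int E_\ini-\varsigma\bar t,\qquad
\int\hat\rho\hat s\ge\int\rho_\ini s_\ini+\int_0^t\!\!\int\hat\sigma+\varsigma\bar t .
\end{equation}

\subsection{Continuation by a Galerkin system}
Let $\mathcal V_N$ be the space of vector valued trigonometric polynomials of degree at most $N$ in each variable. For $t>t_0$ we take
\[
\hat u(t)\in\mathcal V_N,\qquad\hat\theta=\Theta(t),\qquad\hat R=a\hat\rho^{5/3}I .
\]
The constant $a>0$ is so small that $a\hat\rho(t_0)^{5/3}\le t_0^2$. The tensor $\hat R$ is an artificial pressure, as in \cite{FNP01}. Here it is not sent to zero, but becomes part of the defect.

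We require the continuity equation in \eqref{hat}, the momentum equation tested against $\mathcal V_N$, and
\[
c_vM\dot\Theta=\int\hat\St:\nabla\hat u-\Theta\int\hat\rho\dv\hat u .
\]
At $t_0$ the density is continuous. The values $\hat u(t_0+)$ and $\Theta(t_0+)$ are the $L^2(\hat\rho\,dx)$-projections of $\hat u(t_0-)$ and $\hat\theta(t_0-)$ onto $\mathcal V_N$ and onto the constants. The momentum equation, tested against $\mathcal V_N$, then holds across $t_0$.

A local smooth solution is obtained by the usual contraction argument for $(\hat u,\Theta)$, solving for $\hat\rho$ along characteristics. Testing with $\hat u$ and using the continuity equation gives
\[
\frac d{dt}\int\big(\hat E+\tfrac32a\hat\rho^{5/3}\big)=0,\qquad\frac d{dt}\int\hat\rho\hat s=\int\hat\sigma,\qquad\int\hat m=0 .
\]
At $t_0$ the total energy does not increase, and the entropy does not decrease by concavity of the logarithm. Hence \eqref{slack} holds as long as the solution exists.

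The first inequality in \eqref{slack} bounds $\Theta$ from above. Since $\int\hat\rho\log\hat\rho\ge M\log M$, the second bounds $\Theta$ from below and bounds $\iint\hat\sigma$. We have $\int\hat\St:\nabla\hat u\ge\nu\|\nabla\hat u\|_{L^2}^2$. From $\int\hat m=0$ we get $M|\int\hat u|\le C\|\hat\rho\|_{L^{6/5}}\|\nabla\hat u\|_{L^2}$. Thus, \emph{uniformly in $N$},
\begin{equation}\label{apriori}
c\le\hat\theta\le C,\quad|\nabla\hat\theta|\le C,\quad\int\big(\hat\rho|\hat u|^2+\hat\rho^{5/3}\big)\le C,\quad\int\|\hat u\|_{H^1}^2\,dt\le C .
\end{equation}
All norms on $\mathcal V_N$ are equivalent. So on bounded time intervals $\hat\rho$ stays smooth and bounded away from zero, and $\hat u$ stays bounded. The solution is therefore global.

Fix $c'>0$, independent of $N$, so that the weight
\[
w(t)=c'\Big(e^{-t}+\int_0^\infty\frac{\|\hat u(t')\|_{H^1}^2}{\cosh(t-t')}\,dt'\Big)
\]
satisfies $0<w\le1$. Then $\int_0^tw\le C\bar t$ and $|w^{(k)}|\le C_kw$.

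\subsection{Mollification}
Let $h>0$ be small. Take a standard mollifier of width $h$, multiply it by $1-h$, add the constant $h$, and pass to a Fej\'er mean of high order $N$. This gives a trigonometric polynomial $\mathsf k\ge h$ with
\[
\int\mathsf k=1,\qquad\int|y|\,\mathsf k(y)\,dy\le Ch,\qquad|\nabla^k\mathsf k|\le C_kh^{-3-k}.
\]
We use the Galerkin solution with this $N$.

Write $f^h=\mathsf k*f$. Let $\langle f\rangle$ denote a standard mollification in time over the window $|t'-t|\le h^{6/5}$, and let $f_h=\langle f^h\rangle$. Put
\[
\hat p=\hat\rho\hat\theta,\qquad\hat\Pi=\hat\rho\hat u\otimes\hat u+\hat R,\qquad\hat Z=(\hat\rho,\hat m,\hat u,\hat\theta,\hat p,\hat\Pi).
\]
In these variables \eqref{hat} is linear, and $\hat Z_h$ solves it exactly for $t\ge t_0/4$.

Choose a smooth $\chi(t)\in[0,1]$, equal to $0$ for $t\le t_0/3$ and to $1$ for $t\ge2t_0/3$. Define $(\rho^*,m^*,u^*,\theta^*,p^*,\Pi^*)$ as $\hat Z+\chi(\hat Z_h-\hat Z)$, with the correctors
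\[
m^c=-\dot\chi\dv^{-1}(\hat\rho_h-\hat\rho),\qquad\Pi^c=-\mathcal R\big(\dot\chi\,(\hat m_h-\hat m)+\partial_tm^c\big)
\]
added to the second and last components. On $[t_0/3,2t_0/3]$ this changes $\hat Z$ by $O(h)$ in every $C^k$. We obtain smooth fields on $[0,\infty)\times\T^3$, with $C^k$ norms at most $h^{-C_k}$, such that
\begin{gather}
\partial_t\rho^*+\dv m^*=0,\qquad\partial_tm^*+\dv\big(\Pi^*+p^*I-\St(\nabla u^*)\big)=0,\label{star}\\
\rho^*\ge ch,\qquad c\le\theta^*\le C,\qquad c\le p^*/\rho^*\le C,\qquad\Pi^*\ge m^*\otimes m^*/\rho^* .\label{star2}
\end{gather}
The last inequality follows from $\hat R\ge t^2I$ for $t\le2t_0/3$, and from the Cauchy--Schwarz inequality afterwards.

The nonlinear relations between the variables are violated by
\[
J=m^*-\rho^*u^*,\qquad P=p^*-\rho^*\theta^* .
\]
Both vanish for $t\le t_0/3$.

\begin{lemma}\label{lem:comm}
For all $t$ we have $\int\min\{\rho^*,|J|+|P|\}\le Ch^{1/15}\,\bar t^{\,2}\,w^{1/100}$.
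\end{lemma}
\begin{proof}
This is clear for $t\le2t_0/3$. For larger $t$ we have $J=\langle J_1\rangle+J_2$, where
\[
J_1=\hat m^h-\hat\rho^h\hat u^h,\qquad J_2=\big\langle(\hat\rho^h-\hat\rho_h(t))\,\hat u^h\big\rangle .
\]
Interpolation between $L^2$ and $L^6$ gives $\|\hat u(\cdot+y)-\hat u\|_{L^{5/2}}\le C|y|^{7/10}\|\nabla\hat u\|_{L^2}$. Since $\hat\rho$ is bounded in $L^{5/3}$, we get $\|J_1\|_{L^1}\le Ch^{7/10}\|\nabla\hat u\|_{L^2}$. By \eqref{apriori} and the Cauchy--Schwarz inequality in time,
\[
\int\langle|J_1|\rangle\le Ch^{7/10-3/5}=Ch^{1/10}.
\]

Let $\Omega(x)$ be the integral of $|\partial_t\hat\rho^h(\cdot,x)|$ over the time window. We have $\|\nabla\mathsf k\|_{L^1}\le C/h$, because Fej\'er means do not increase $L^1$ norms. The continuity equation therefore gives
\[
\int\Omega\le Ch^{-1}\int_{|t'-t|\le h^{6/5}}\|\hat m\|_{L^1}\,dt'\le Ch^{1/5}.
\]
The set $\{\Omega>h^{1/10}\rho^*\}$ thus carries $\rho^*$-mass at most $Ch^{1/10}$. Outside it, $|\hat\rho^h(t')-\hat\rho_h(t)|\le2h^{1/10}\hat\rho^h(t')$ throughout the window. There we get
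\[
|J_2|\le2h^{1/10}\big\langle|\hat m^h|+|J_1|\big\rangle,
\]
and the right-hand side has integral at most $Ch^{1/10}$. The same splitting for $P$ gives $\|P\|_{L^1}\le Ch+C\int\Omega$, since $\hat\theta$ is bounded and Lipschitz in $x$. So the integral in the lemma is at most $Ch^{1/10}$.

For $t\ge t_0+1$ the function $\hat\theta$ is constant in space, and $\|\hat m\|_{L^1}\le C\|\hat u\|_{H^1}$. Hence
\[
\|J\|_{L^1}+\|P\|_{L^1}\le C\big\langle\|\hat u\|_{H^1}\big\rangle+C\int\Omega\le Ch^{-1}w^{1/2}.
\]
For $t\le t_0+1$ we have $w\ge c$. Finally, taking a geometric mean with weights $\frac{49}{50}$ and $\frac1{50}$, we get $\min\{h^{1/10},h^{-1}w^{1/2}\}\le h^{1/15}w^{1/100}$.
\end{proof}

\subsection{Splitting off the defect}
We choose a small $\omega>0$, then a large $A_0$, and then a small $h$. Put
\begin{gather*}
y=h\,\bar t^{\,2}w+A_0\frac{|J|^2+P^2}{(\rho^*)^2},\qquad\rho=\frac{\rho^*}{1+y},\qquad u=u^*,\qquad\theta=(1-\omega\bar t^{\,2})\,\theta^*,\\
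n=\rho^*-\rho,\qquad j=m^*-\rho u,\qquad R=\Pi^*-\rho u\otimes u+\big(p^*-\rho\theta+c_E(t)\big)I .
\end{gather*}
The function $c_E$ is defined by $\int(E+\frac12\tr R)=\int E_\ini$. By \eqref{star}, the first two equations in \eqref{DS} hold. Since $n\le\rho^*\min\{1,y\}$ and $|P|\le C\rho^*$, Lemma \ref{lem:comm} gives
\begin{equation}\label{nsmall}
\int(n+|P|)\le CA_0\,h^{1/15}\,\bar t^{\,2}w^{1/100}.
\end{equation}

\begin{lemma}\label{lem:room}
For suitable $\omega,A_0$ and all small $h$,
\[
R-\frac{j\otimes j}{n}\ge\frac\varsigma3\,\bar t\,I,\qquad\int\rho s\ge\int\rho_\ini s_\ini+\int_0^t\!\!\int\sigma+\frac\varsigma2\,\bar t .
\]
\end{lemma}
\begin{proof}
Below, $o(1)$ tends to zero with $h$, uniformly in $t$. Errors due to the mollification vanish for $t\le t_0/3$, so we may write them as $o(1)\bar t$.

\textit{Energy.} The first inequality in \eqref{slack} is linear in $\hat Z$. Hence
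\[
\int\big(\tfrac12\tr\Pi^*+c_vp^*\big)\le\int E_\ini-(\varsigma-o(1))\bar t .
\]
Moreover,
\[
E+\tfrac12\tr R=\tfrac12\tr\Pi^*+c_vp^*+(\tfrac32-c_v)(p^*-\rho\theta)+\tfrac32c_E .
\]
By \eqref{nsmall}, $\|p^*-\rho\theta\|_{L^1}\le(C\omega+o(1))\bar t$. So $c_E\ge\varsigma\bar t/3$ if $\omega$ and $h$ are small.

\textit{Entropy.} The function $\mathsf s(\rho,p)=\rho\,(c_v\log(p/\rho)-\log\rho)$ is concave, and $\St:\nabla u/\theta$ is convex in $(\nabla u,\theta)$. The space-time integral of $|\nabla\log\hat\theta|^2$ changes by $O(h)$ under mollification, because $\hat\theta$ is smooth before $t_0$ and constant in space afterwards. Jensen's inequality and \eqref{slack} therefore give
\[
\int\mathsf s(\rho^*,p^*)\ge\int\rho_\ini s_\ini+\int_0^t\!\!\int\sigma^*+(\varsigma-o(1))\bar t,
\]
where $\sigma^*$ is computed from $(u^*,\theta^*)$. They also give $\int_0^\infty\!\int\sigma^*\le C$. Next, $\sigma\le(1+2\omega\bar t)\sigma^*$, and by \eqref{star2}
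\[
\int\rho s\ge\int\mathsf s(\rho^*,p^*)-C\omega\bar t-C\log(1/h)\int(n+|P|).
\]
With \eqref{nsmall}, the second assertion follows for small $\omega$ and $h$. We now fix $\omega$.

\textit{Positivity.} Since $j-nu=J$, a direct computation gives
\[
R-\frac{j\otimes j}n=\Big(\Pi^*-\frac{m^*\otimes m^*}{\rho^*}\Big)+(p^*-\rho\theta+c_E)I-\frac{J\otimes J}{y\rho^*}.
\]
By \eqref{star2} it is enough to show that
\begin{equation}\label{pos}
\frac{p^*}{\rho^*}\ge\frac\theta{1+y}+\frac{|J|^2}{y(\rho^*)^2}.
\end{equation}
This is clear for $t\le t_0/3$. For $t\ge t_0/3$ we have $\theta^*-\theta\ge2\omega'$ for some $\omega'\in(0,c/2)$ depending on $\omega$, with $c$ as in \eqref{star2}. The last term in \eqref{pos} is at most $1/A_0\le\omega'$.

If $|P|\le\omega'\rho^*$, then $p^*/\rho^*\ge\theta+\omega'$ and \eqref{pos} holds. Otherwise $y\ge A_0\omega'^2$. For large $A_0$ this gives $\theta/(1+y)\le c/2$, and \eqref{pos} follows from $p^*/\rho^*\ge c$.
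\end{proof}

\subsection{Conclusion}
Let $\zeta$ be a positive multiple of $w$, with a factor independent of $h$, such that $\int_0^t\zeta\le\varsigma\bar t/4$. Define
\[
B=K(t)\,n+c_S(t),\qquad K(t)=h^{-1/30}\,\bar t^{\,-1}w^{-1/100},
\]
where $c_S$ is determined by
\[
\int(\rho s-B)=\int\rho_\ini s_\ini+\int_0^t\!\!\int(\sigma+\zeta).
\]
By \eqref{nsmall}, $K\int n\le CA_0h^{1/30}\bar t$. So Lemma \ref{lem:room} gives $c_S\ge0$ for small $h$. The function $B$ is smooth up to $t=0$ and vanishes there, since $n$ is $t^2$ times a smooth function. Finally set
\[
Q=-F-\dv^{-1}\partial_t\big(E+\tfrac12\tr R\big),\qquad G=H+\dv^{-1}\big(\partial_t(\rho s-B)-\sigma\big).
\]
By the choice of $c_E$ and $c_S$, the last two equations in \eqref{DS} hold.

All norms in \eqref{st1} are bounded by $(hw)^{-C}$. We have $\rho\ge h^C$, $\zeta\ge cw$ and $n\ge ch^2\bar t^{\,2}w$. By Lemma \ref{lem:room}, $\cM$ is positive definite with $\det\cM\ge n(\varsigma\bar t/3)^3$, so $\cM\ge(h\bar tw)^CI$. Take
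\[
\e=(h\,\bar t\,w)^{C_0},
\]
with $C_0$ large and independent of $h$. For small $h$ this is a scale with $\e\le t^2$, and $A\log(1/\e)\le K(t)$ for all $t$. Hence we have an $\e$-state.

Near $t=0$ we have $|\cM|\le C_ht$ and $n\ge c_ht^2$, so $[D]_\e$ stays bounded. The values at $t=0$ are those stated in Proposition \ref{prop:init}. This completes the proof of the proposition, and with it the proof of Theorem \ref{thm}. \qed

\end{document}
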